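# Uninorm logic is decidable, and UL, IUL, MTL and IMTL are coNEXPTIME-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that uninorm logic UL and involutive uninorm logic IUL are decidable. More precisely, theoremhood and finite consequence are coNEXPTIME-complete for UL, IUL, monoidal t-norm logic MTL and its involutive extension IMTL. So are the equational theory of semilinear commutative residuated lattices and the universal theory of totally ordered commutative monoids. For MTL, the best previous bounds were coNP-hardness and an Ackermannian upper bound.

## 1. Introduction

In this paper a *chain* is a totally ordered commutative residuated lattice $(A,\wedge,\vee,\cdot,\to,1)$. Thus $(A,\cdot,1)$ is a commutative monoid, and $ab\le c$ iff $a\le b\to c$. Subdirect products of chains are called *semilinear*. A *pointed* chain has an extra constant $f$. It is *involutive* if $\neg\neg x=x$, where $\neg x=x\to f$.

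- A *UL-chain* is a pointed chain with a constant $\bot$ naming its least element. An *IUL-chain* is an involutive UL-chain.
- An *MTL-chain* is a UL-chain in which $1$ is greatest and $f=\bot$. An *IMTL-chain* is an involutive MTL-chain.

For each of the corresponding logics L, we have $\Gamma\vdash_{\mathrm L}\varphi$ iff every valuation in an L-chain that makes all members of $\Gamma$ at least $1$ also makes $\varphi$ at least $1$ [EG, MM]. MTL is the logic of left-continuous t-norms [JM], and UL is the logic of residuated uninorms [MM].

The idempotent semilinear involutive algebras are the Sugihara monoids, the models of R-mingle. Fussner and Galatos [FG] describe them concretely, and close by proposing the analysis of other semilinear classes. Without idempotence, even the basic algorithmic questions have been open.

### Previous results

- MTL and IMTL are decidable by the finite embeddability method of Blok and van Alten [BvA]; see [CMM].
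- The first complexity bound for MTL, due to Balasubramanian, Lang and Ramanayake [BLR], was hyper-Ackermannian. It was improved to an Ackermannian bound in 2026 [Ack]. The best lower bound known to me is coNP-hardness. Łukasiewicz, Gödel, product and basic logic are coNP-complete; see [Ha].
- To my knowledge, the decidability of UL and IUL has been open since their introduction in [MM]. See [MPT] for background.
- Draisma, Metcalfe and Santschi [DMS] recently proved that the universal theory of totally ordered commutative monoids is decidable. Their theorem states no complexity bound. It also does not cover residuation: in the language of ordered monoids, $c=a\to b$ is itself a universally quantified condition.

### New results

**Theorem 1.** The following problems are coNEXPTIME-complete under polynomial-time reductions.

1. For each L among UL, IUL, MTL and IMTL: theoremhood in L, consequence from finitely many premises in L, and the universal theory of L-chains.
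2. The equational and quasi-equational theories of semilinear commutative residuated lattices, with or without involution, and the universal theories of the corresponding chains.
3. The universal theory of totally ordered commutative monoids.

Moreover, theoremhood is coNEXPTIME-hard for every logic between UL and IMTL.

By the nondeterministic time hierarchy theorem, none of these problems is in coNP.

**Theorem 2.** A quantifier-free formula of length $N$ that is satisfiable in an MTL-chain is satisfiable in one with at most $2^{2^{O(N^2\log N)}}$ elements. The same holds for IMTL-chains.

Section 2 translates satisfiability into a problem about two-colourings of $\mathbb N^n$. Section 3 shows that on each residue class modulo a small integer, the two colours have disjoint convex hulls. Section 4 uses this to turn any solution into one with a short description. Sections 5 and 6 prove the upper and lower bounds. Section 6 depends only on Section 2.

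The induction on linear forms in Section 4 is in the spirit of the descriptions of orders in [Ro, DMS]. Its use of Diophantine approximation follows an idea of Frank and Tardos [FT].

### Standard tools

Throughout, $0\in\mathbb N$, $n\ge2$, and $\|\cdot\|$ is the $\ell^1$ norm. Besides Cramer's rule we use three standard results.

- **Pottier's bound** [Po]. If $M$ is an integer $e\times d$ matrix with entries of absolute value at most $h$, then the monoid $\{x\in\mathbb N^d:Mx=0\}$ is generated by its elements of norm at most $(1+dh)^e$.
- **The Lenstra–Kannan algorithm** [Ka]. Feasibility of an integer linear program with $d$ variables and bit size $b$ is decidable in time $d^{O(d)}b^{O(1)}$.
- **Dirichlet's theorem.** For reals $\alpha_1,\dots,\alpha_d$ and an integer $Q\ge1$, there is an integer $1\le q\le Q^d$ such that every $q\alpha_i$ is within $1/Q$ of an integer.

## 2. Chains and colourings

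A *colouring* is a map $\chi:\mathbb N^n\to\{0,1\}$. It is *2-asummable* if there is no equation
$$x_1+x_2=y_1+y_2\qquad\text{with }\chi(x_1)=\chi(x_2)=0,\quad \chi(y_1)=\chi(y_2)=1 .$$
The points need not be distinct. The term comes from threshold logic [Mu]. Define
$$u\preceq v\iff \chi(x+u)\le\chi(x+v)\text{ for all }x\in\mathbb N^n,$$
and write $u\approx v$ if $u\preceq v\preceq u$. The preorder $\preceq$ is compatible with addition. If $\chi$ is 2-asummable then $\preceq$ is total, because $(x+v)+(y+u)=(x+u)+(y+v)$.

**Lemma 3.** For every 2-asummable $\chi$ there are an involutive chain $A_\chi$ and a monoid homomorphism $x\mapsto[x]$ from $\mathbb N^n$ to $A_\chi$ with the following properties.

1. $[u]\le[v]$ iff $u\preceq v$, and $[u]\le f$ iff $\chi(u)=0$.
2. Suppose that $\chi(u+v)=0$, and that $\chi(x+u)=\chi(y+v)=0$ always implies $\chi(x+y)=0$. Then $[v]=\neg[u]$.
3. If $e\preceq0$ for every unit vector $e$, then $A_\chi$ is an IMTL-chain.
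4. If $\approx$ has $d<\infty$ classes, then $|A_\chi|\le d+1$.

*Proof.* We use Girard's phase semantics [Gi]. Put $D=\chi^{-1}(0)$ and $X^\perp=\{y:X+y\subseteq D\}$. The sets $X=X^{\perp\perp}$, ordered by inclusion, form an involutive commutative residuated lattice with
$$X\cdot Y=(X+Y)^{\perp\perp},\qquad 1=\{0\}^{\perp\perp},\qquad f=D,\qquad \neg X=X^\perp .$$
The map $[x]=\{x\}^{\perp\perp}$ is a monoid homomorphism.

Every $X^\perp$ is a down-set of the total preorder $\preceq$. So the lattice is a chain, and (4) holds. In (3), the down-set $1$ contains $0$ and hence everything, so $1$ is greatest and $f=\neg1$ is least. Part (1) follows from the definitions. The two hypotheses of (2) say that $[v]\subseteq\{u\}^\perp$ and $\{u\}^\perp\subseteq[v]$. ∎

A *rule* is a tuple $(u_1,\dots,u_r\mid v_1,\dots,v_s)$ of vectors in $\mathbb N^n$ of norm at most $2$, where $r,s\in\{1,2\}$. An *instance* of the rule is a tuple $(x_1,\dots,x_r\mid y_1,\dots,y_s)$ such that
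$$x_i-u_i\in\mathbb N^n,\qquad y_j-v_j\in\mathbb N^n,\qquad \sum_i(x_i-u_i)=\sum_j(y_j-v_j).$$
The instance is a *violation* for $\chi$ if all $x_i$ have colour $0$ and all $y_j$ have colour $1$. Thus the rule $(0,0\mid0,0)$ expresses 2-asummability, and $(v\mid u)$ expresses $u\preceq v$.

A *system* consists of a set of rules containing $(0,0\mid0,0)$, together with prescribed colours for some points of norm at most $2$. A *solution* is a colouring with the prescribed colours and no violations. This notion is symmetric in the two colours: we may exchange them if we also exchange the two sides of every rule.

**Lemma 4.** Satisfiability of quantifier-free formulas in involutive chains reduces in nondeterministic polynomial time to solvability of systems. The dimension $n$ is linear in the length of the formula.

*Proof.* Eliminate $\to$ and $f$ using $a\to b=\neg(a\cdot\neg b)$ and $f=\neg1$. Let $S$ be the set of subterms. Guess a total preorder $\sqsubseteq$ on $S$ that makes the formula true. Take two unit vectors $e_t,\bar e_t$ for each $t\in S$. Besides 2-asummability, the system requires:

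- $e_1\approx0$, $\ e_{s\cdot t}\approx e_s+e_t$ and $e_{\neg t}\approx\bar e_t$, whenever the term on the left is in $S$;
- $e_{s\wedge t}\approx e_{\min(s,t)}$ and $e_{s\vee t}\approx e_{\max(s,t)}$ likewise, with a minimum and maximum chosen according to $\sqsubseteq$;
- the rule $(e_t,\bar e_t\mid0)$ for each $t\in S$;
- $\chi(e_s+\bar e_t)=0$ iff $s\sqsubseteq t$.

Suppose a valuation in an involutive chain induces $\sqsubseteq$. Let $\pi$ be the monoid homomorphism sending $e_t$ and $\bar e_t$ to the values of $t$ and $\neg t$. Put $\chi(x)=0$ iff $\pi(x)\le f$. The listed requirements hold because $ab\le f$ iff $a\le\neg b$.

For 2-asummability, write any equation $x_1+x_2=y_1+y_2$ as $x_1=a+b$, $x_2=c+d$, $y_1=a+c$, $y_2=b+d$, with $a,b,c,d\in\mathbb N^n$. If $\pi(c)\le\pi(b)$ then $\pi(y_1)\le\pi(x_1)$. Otherwise $\pi(y_2)\le\pi(x_2)$. So the equation is not a violation.

Conversely, let $\chi$ be a solution. Lemma 3 gives $[\bar e_t]=\neg[e_t]$, and hence $[e_s]\le[e_t]$ iff $s\sqsubseteq t$. Give each variable $t$ the value $[e_t]$. By induction every $t\in S$ has value $[e_t]$, so the formula holds in $A_\chi$. ∎

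## 3. Convexity on residue classes

Let $m$ be twice the least power of two that is at least $n+1$. Then $m\le4n$. In this section $\chi$ is 2-asummable.

Call $d\in\mathbb Z^n$ *increasing* if $\chi(z)\le\chi(z+d)$ whenever $z,z+d\in\mathbb N^n$. By 2-asummability,
$$\chi(x)=0\text{ and }\chi(x+d)=1\text{ for some }x\quad\Longrightarrow\quad d\text{ is increasing}.\tag{1}$$

**Lemma 5.** Within each residue class modulo $m\mathbb Z^n$, the points of colour $0$ and the points of colour $1$ have disjoint convex hulls.

*Proof.* Suppose not. Then $0$ is a convex combination of differences $y-x$, where $x,y$ lie in the class, $\chi(x)=0$ and $\chi(y)=1$. By Carathéodory's theorem at most $n+1$ differences are needed, with rational weights. Repeating pairs and clearing denominators gives
$$\sum_{i=1}^{m/2}N_i(y_i-x_i)=0,\qquad \chi(x_i)=0,\quad\chi(y_i)=1,$$
with integers $N_i\ge2$. Put $d_i=(y_i-x_i)/m\in\mathbb Z^n$. The colour changes from $0$ to $1$ somewhere along $x_i,x_i+d_i,\dots,y_i$. So $d_i$ is increasing by (1).

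If two points of the same colour have an integral midpoint, then the midpoint has that colour, by 2-asummability. Taking midpoints repeatedly, we see that $\bar x=\frac2m\sum x_i$ is an integer point of colour $0$, and $\bar y=\frac2m\sum y_i$ is an integer point of colour $1$.

We now walk from $\bar y$ to $\bar x$ inside $\mathbb N^n$ using only the steps $d_i$. This is a contradiction, since these steps are increasing. For $0\le t\le1$ put
$$a_i=\min(\lfloor tN_i\rfloor,\,N_i-2),\qquad b_i=tN_i-a_i\in[0,2].$$
Since $\sum N_id_i=0$,
$$\bar y+\sum_i a_id_i=\frac1m\sum_i\big((2-b_i)y_i+b_ix_i\big).$$
The left side is integral and the right side is nonnegative. This point is $\bar y$ at $t=0$ and $\bar x$ at $t=1$. As $t$ grows, each $a_i$ increases in unit jumps, and at a jump $b_i$ drops from $1$ to $0$. So simultaneous jumps can be made one at a time without leaving $\mathbb N^n$. ∎

**Lemma 6.** Let $g\in\mathbb N^n$, and let $x_1,\dots,x_d\in\mathbb N^n$ be congruent modulo $m$. Let $t_i>E\ge0$ be reals such that, for $l\in\mathbb N$,
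$$\chi(x_i+lg)=0\ \text{ if }l<t_i-E,\qquad \chi(x_i+lg)=1\ \text{ if }l>t_i .$$
If $\sum\lambda_i(x_i,1)=0$ in $\mathbb R^{n+1}$, then $|\sum\lambda_it_i|\le(E+m)\sum|\lambda_i|$.

*Proof.* Otherwise, changing the sign of $\lambda$ if necessary, $\sum\lambda_it_i>(E+m)\sum|\lambda_i|$. Choose $l_i\in m\mathbb N$ in $[t_i-E-m,\,t_i-E)$ when $\lambda_i>0$, and in $(t_i,\,t_i+m]$ when $\lambda_i<0$. Then $\sum\lambda_il_i>0$.

Increase one $l_i$ with $\lambda_i<0$, through real values, until this sum is $0$. The point $x_i+l_ig$ stays in the convex hull of the points of colour $1$ in the class. Now $\sum\lambda_i(x_i+l_ig,1)=0$, which contradicts Lemma 5. ∎

## 4. Solutions with short descriptions

A *frame* of length $d$ is a list $(w_1,L_1),\dots,(w_d,L_d)$, where the $w_i$ are linearly independent integer linear forms on $\mathbb R^n$ and the $L_i$ are positive integers. Its *height* is the largest absolute value among the coefficients and the $L_i$.

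The *signature* of $x\in\mathbb N^n$ is the list $w_1(x),w_2(x),\dots$, stopped at the first $i$ with $|w_i(x)|>L_i$. For that $i$, only the sign of $w_i(x)$ is recorded. A *cell* is a class of points with the same signature. It is *outer* if such an $i$ exists, and *inner* otherwise.

There are finitely many cells. If $d=n$, the inner cells are singletons. A colouring is *adapted* to the frame if it is constant on every outer cell.

**Theorem 7.** Every solvable system in dimension $n$ has a solution that is constant on all cells of some frame of length $n$ and height at most $2^{n^{O(n^2)}}$.

Every solution is adapted to the empty frame. So Theorem 7 follows from $n$ applications of the next proposition, starting with $H=2$.

**Proposition 8.** Suppose a system has a solution $\chi$ adapted to a frame of length $d<n$ and height at most $H$, where $H\ge2$. Then it has a solution adapted to a frame of length $d+1$ and height at most $H^{n^{O(n)}}$.

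The proof occupies the rest of this section. Call a quantity *small* if its absolute value is at most $H^{n^{O(1)}}$, and *moderate* if it is at most $H^{n^{O(n)}}$. All implied constants are absolute. In particular they do not depend on $\chi$.

### 4.1 Preparations

Let $V\ne0$ be the common kernel of $w_1,\dots,w_d$ in $\mathbb R^n$, and put $K=V\cap\mathbb N^n$. Every cell $C$ satisfies $C+K\subseteq C$. Each inner cell has the form $(x+V)\cap\mathbb N^n$. Call a cell *mixed* if it contains both colours. Mixed cells are inner.

There is a small integer $R\ge2$ with the following properties.

- **(P1)** The monoid $K$ is generated by $G=\{k\in K:\|k\|\le R\}$.
- **(P2)** Every point of a cell lies coordinatewise above a point of the same cell of norm at most $R$.
- **(P3)** For every instance of a rule, there is an instance of the same rule whose points lie in the same respective cells and have norm at most $R$.

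Indeed, each statement concerns $O(n)$ linear equations and inequalities in $O(n)$ nonnegative integer unknowns, with coefficients $O(H)$. Add slack variables and one homogenizing variable, and apply Pottier's bound. This argument also works for $d=n$. Note that $|G|$ is small.

Fix a point $x_C\in C$ of norm at most $R$ in each cell. A real function $\tau$ on a set of cells is *$E$-affine* if
$$\Big|\sum\lambda_C\tau(C)\Big|\le E\sum|\lambda_C|$$
whenever $\sum\lambda_C(x_C,1)=0$ and the $x_C$ with $\lambda_C\ne0$ are congruent modulo $m$. This property persists when $E$ is increased.

**Lemma 9 (gaps).** If $E$ is a small positive integer and $\tau$ is $E$-affine, then there is a moderate integer $L\ge E$ such that no $|\tau(C)|$ lies in $(L,4L]$.

*Proof.* By Cramer's rule there is a small integer $S$ such that any $n+2$ of the vectors $(x_C,1)$ satisfy a nontrivial integer relation with $\sum|\lambda_C|\le S$. Put $B_a=E(5S)^a$ for $0\le a\le(n+1)m^n$. These numbers are moderate.

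Suppose each interval $(B_a,4B_a]$ contains some $|\tau(C_a)|$. Then $n+2$ of the points $x_{C_a}$ are congruent modulo $m$. Take a relation among them as above, and let $a$ be the largest index with a nonzero coefficient. The coefficients sum to zero, so $a\ge1$. Then
$$B_a<|\tau(C_a)|\le4SB_{a-1}+ES\le B_a,$$
a contradiction. ∎

Let $I\neq\varnothing$ be the set of coordinates that do not vanish identically on $V$. Two cases of Proposition 8 are immediate. If there is no mixed cell, append any coordinate form from $I$ to the frame, with bound $1$. If a coordinate in $I$ vanishes on $K$, then by (P2) it is at most $R$ on all inner cells, and we append it with bound $R$.

We may therefore assume that a mixed cell exists, and that some $p\in K$ has $p_i\ge1$ for all $i\in I$. Choose $p$ to be a sum of at most $n$ elements of $G$. Then for $x,y\in\mathbb N^n$ and $M\in\mathbb N$,
$$x-y\in V\text{ and }M\ge\|y\|\quad\Longrightarrow\quad x+Mp-y\in K.\tag{2}$$
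In particular, $K$ generates the group $\Lambda=V\cap\mathbb Z^n$ and spans $V$.

**Lemma 10.** After exchanging the colours if necessary, one of the following holds.

- **(A)** There is a real linear form $w$ on $V$ that takes both signs on $K$, such that every $z\in\Lambda$ with $w(z)>0$ is increasing.
- **(B)** There is $N\in\mathbb N$ such that $\chi(x+Np)=1$ for every $x$ in a mixed cell.

*Proof.* The set $P=\{k'-k:k,k'\in K,\ k\preceq k'\}$ is a submonoid of $\Lambda$, and $P\cup-P=\Lambda$.

Suppose $P\ne\Lambda$. Then $\Lambda/(P\cap-P)$ is a nonzero finitely generated totally ordered abelian group. Its quotient by its largest proper convex subgroup embeds in $\mathbb R$, by Hölder's theorem. This gives a nonzero linear form $w$ on $V$ with $w\ge0$ on $P$.

Let $z=k'-k$ with $k,k'\in K$ and $w(z)>0$. Then $-z\notin P$, so $k'\not\preceq k$. Hence $z$ is increasing by (1). If $w$ takes both signs on $K$, we have (A).

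Otherwise, exchanging the colours and negating $w$ if necessary, $w\ge0$ on $K$. Then $w(p)>0$ by (2). In a mixed cell fix a point $y$ of colour $1$. For $x$ in that cell and $N>\|y\|$, (2) gives $w(x+Np-y)>0$, so $\chi(x+Np)=1$. Since there are finitely many cells, (B) holds.

Now suppose $P=\Lambda$. For each $k\in G$ there are $a,b\in K$ with $a\preceq a+k$ and $b+k\preceq b$. Hence $a+b+k\approx a+b$. Summing these elements $a+b$ over $G$ gives $k^*\in K$ with $k^*+k\approx k^*$ for all $k\in K$. Choose $N$ with $Np-k^*\in K$. Then $Np+k\approx Np$ for all $k\in K$.

Exchanging the colours if necessary, $0\preceq Np$. Let $x,y$ lie in the same mixed cell, with $\chi(y)=1$. By (2), $x+k=y+k'$ for some $k,k'\in K$. So $\chi(x+Np)=\chi(y+Np)\ge\chi(y)=1$, and (B) holds. ∎

The form in (A) may be irrational, and we have no bound on the number $N$ in (B). In both cases we shall change the colouring.

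### 4.2 Case (A)

Scale $w$ so that $\max_{k\in G}|w(k)|=1$. Choose a basis of $V$ inside $G$, and complete it to a basis of $\mathbb R^n$ with unit vectors. Extend $w$ by $0$ on those unit vectors. Let $\Delta$ be the absolute determinant of this basis. By Cramer's rule, $\Delta$ and the coefficients of $w$ are small, and the coefficients of $\Delta w$ lie in the group generated by $w(K)$.

The finitely generated monoid $w(K)\subseteq\mathbb R$ has elements of both signs. So it either equals $\eta\mathbb Z$ for some $0<\eta\le1$, or is dense in $\mathbb R$. In the dense case put $\eta=0$. In both cases, every open interval of length greater than $\eta$ meets $w(K)$.

For each cell put
$$\theta(C)=\sup\{w(x):x\in C,\ \chi(x)=0\}.$$
This is $+\infty$ on cells of constant colour $0$ and $-\infty$ on cells of constant colour $1$. By (A) it is finite on mixed cells, and for every cell $C$ and $x\in C$,
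$$w(x)<\theta(C)\Rightarrow\chi(x)=0,\qquad w(x)>\theta(C)\Rightarrow\chi(x)=1.\tag{3}$$

**Step 1: $\theta$ is $m\eta$-affine on the mixed cells.** Choose $k_0\in K$ with $w(x_C+k_0)<\theta(C)$ for all mixed $C$. Let $g\in K$ with $w(g)>0$. Apply Lemma 6 to the points $x_C+k_0$, with $E=0$ and
$$t_C=\big(\theta(C)-w(x_C+k_0)\big)/w(g).$$
It shows that $\theta$ is $m\,w(g)$-affine. Now take the infimum over $g$.

**Step 2: each rule gives an inequality.** Consider an instance of a rule, with $x_i\in C_i$ and $y_j\in C'_j$. Put $\delta=\sum u_i-\sum v_j=\sum x_i-\sum y_j$, so $\|\delta\|\le8$. We claim that if all $\theta(C_i)>-\infty$ and all $\theta(C'_j)<+\infty$, then
$$\sum_i\theta(C_i)-\sum_j\theta(C'_j)\le w(\delta)+3\eta.\tag{4}$$

Suppose not. Then there are reals $a_i\le\theta(C_i)-w(x_i)$, $\ b_j\ge\theta(C'_j)-w(y_j)$ and $\varepsilon>\eta$ with $\sum a_i-\sum b_j>3\varepsilon$. Modify the instance as follows.

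- If $r=2$, choose $k\in K$ with $a_2-\varepsilon<w(k)<a_2$, and add it to $x_2$ and $y_1$. Otherwise put $k=0$.
- If $s=2$, choose $k'\in K$ with $b_2<w(k')<b_2+\varepsilon$, and add it to $x_1$ and $y_2$. Otherwise put $k'=0$.
- The interval $(b_1-w(k),\,a_1-w(k'))$ has length greater than $\varepsilon$. Choose $k''\in K$ with $w(k'')$ in this interval, and add it to $x_1$ and $y_1$.

The result is an instance in the same cells. By (3) it is a violation for $\chi$. This contradiction proves (4).

**Step 3: removing large thresholds.** By Step 1 and Lemma 9, there is a moderate integer $L$ such that no $|\theta(C)|$ lies in $(L,4L]$, and $L\ge|w(z)|+3$ whenever $\|z\|\le8$. Call a cell *live* if $|\theta(C)|\le L$. Live cells are mixed.

Define $\chi'$ to be $0$ on cells with $\theta>L$, to be $1$ on cells with $\theta<-L$, and to agree with $\chi$ on live cells. This changes no outer cell. By (3) it changes no prescribed colour. We claim:

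> $(*)$ If a colouring agrees with $\chi'$ outside the live cells, then all points of any violation for it lie in live cells.

Such a violation has $\theta(C_i)\ge-L$ and $\theta(C_j')\le L$ for all $i,j$. The right side of (4) is at most $L$. So (4) gives $\theta(C_i)\le4L$ and $\theta(C'_j)\ge-4L$. By the choice of $L$, all these cells are live, which proves $(*)$.

In particular, a violation for $\chi'$ would be a violation for $\chi$. So $\chi'$ is a solution.

**Step 4: rounding.** For each residue class $\rho$ modulo $m$, consider the vectors $(x_C,1)$ with $C$ mixed and $x_C\in\rho$. Choose a basis $(x_B,1)$, $B\in\mathcal B_\rho$, of their span from among them. Cramer's rule gives a small positive integer $\Delta_\rho$ and small integers $\lambda_{C,B}$ with
$$\Delta_\rho\,(x_C,1)=\sum_{B\in\mathcal B_\rho}\lambda_{C,B}\,(x_B,1).$$
By Step 1 there is a small integer $S\ge\max(R,8)$ such that, for all mixed $C$,
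$$\sum_B|\lambda_{C,B}|\le S,\qquad\Big|\theta(C)-\sum_B\lambda_{C,B}\frac{\theta(B)}{\Delta_\rho}\Big|\le S\eta.\tag{5}$$

Apply Dirichlet's theorem to the coefficients of $w$ and all the numbers $\theta(B)/\Delta_\rho$. There are at most $n+(n+1)m^n$ numbers in total. We obtain a moderate integer $q\ge1$ such that $q$ times each of them is within $1/(10S)$ of an integer.

*Suppose $qS\eta>1/10$.* Then $\eta>0$ and $1/\eta$ is moderate. The form $\Delta w/\eta$ has moderate integer coefficients and is nonzero on $V$. Append it to the frame with bound $\lceil\Delta L/\eta\rceil$. By (3), $\chi'$ is adapted to the new frame.

*Suppose $qS\eta\le1/10$.* Round the coefficients of $qw$ to obtain an integer form $w'$. Then $|w'(z)-qw(z)|\le1/10$ whenever $\|z\|\le S$. In particular, $w'$ is nonzero on some element of $G$. By (5), for each live $C$ the number $q\theta(C)$ is within $1/5$ of an integer $\theta'(C)$, and $|\theta'(C)|\le qL$.

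For an instance whose cells are all live, (4) gives
$$\sum_i\theta'(C_i)-\sum_j\theta'(C'_j)-w'(\delta)\le3q\eta+\tfrac45+\tfrac1{10}<1 .$$
The left side is an integer, so
$$\sum_i\theta'(C_i)-\sum_j\theta'(C'_j)\le w'(\delta).\tag{6}$$

Let $\chi''$ agree with $\chi'$ outside the live cells. For $x$ in a live cell $C$, put
$$\chi''(x)=\begin{cases}0&\text{if }w'(x)<\theta'(C),\\ \chi(x)&\text{if }w'(x)=\theta'(C),\\ 1&\text{if }w'(x)>\theta'(C).\end{cases}$$

By $(*)$, a violation for $\chi''$ lies in live cells. It therefore satisfies $w'(x_i)\le\theta'(C_i)$ and $w'(y_j)\ge\theta'(C'_j)$. By (6) all of these are equalities, so it is a violation for $\chi$. Hence $\chi''$ has no violations.

A prescribed point $x$ of colour $0$ in a live cell $C$ has $w(x)\le\theta(C)$. So $w'(x)\le\theta'(C)+3/10$, whence $w'(x)\le\theta'(C)$ and $\chi''(x)=0$. The argument for colour $1$ is symmetric.

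Thus $\chi''$ is a solution. It is adapted to the frame extended by $(w',qL)$. This completes case (A).

### 4.3 Case (B)

Let $g$ be a $\preceq$-greatest element of $G$, and put $J=nR$. Then $0\preceq g$, $\ p\preceq ng$ and $Rp\preceq Jg$. Moreover,
$$0\preceq k+g\qquad\text{for all }k\in K.\tag{7}$$
For otherwise $k+g\preceq0$, so $nNk+Np\preceq nN(k+g)\preceq0$. If $x$ has colour $0$ and lies in a mixed cell, then $x+nNk+Np$ has colour $0$, contrary to (B).

For each cell put
$$t(C)=\sup\big(\{0\}\cup\{l\in\mathbb N:\chi(x+lg)=0\text{ for some }x\in C\}\big).$$
This is $\infty$ on cells of constant colour $0$, and $0$ on cells of constant colour $1$. It is finite on mixed cells, by (B) and $Np\preceq nNg$. For $x\in C$ and $l\in\mathbb N$ we have
$$\chi(x+lg)=1\ \text{ if }l>t(C),\qquad\chi(x+lg)=0\ \text{ if }\|x\|\le R\text{ and }l<t(C)-J.\tag{8}$$

Only the second statement, for mixed $C$, needs proof. Choose $y\in C$ with $\chi(y+t(C)g)=0$. By (2), $y+Rp=x+k$ for some $k\in K$. Then (7) gives
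$$x+lg\preceq x+k+(l+1)g=y+Rp+(l+1)g\preceq y+t(C)g ,$$
as required.

**Step 1: removing large thresholds.** By (8) and Lemma 6, $t$ is $(J+m)$-affine on the mixed cells with $t>J$. Lemma 9 gives a moderate integer $L\ge2J+2$ such that no $t(C)$ lies in $(L,4L]$.

Let $\chi'$ be $0$ on cells with $t>L$, and equal to $\chi$ elsewhere. This changes no outer cell. By (8) it changes no point of norm at most $R$, so the prescribed colours are kept.

Suppose $\chi'$ has a violation, with $x_i\in C_i$ and $y_j\in C'_j$. Then all $t(C'_j)\le L$. It is not a violation for $\chi$, so we may assume $t(C_1)>L$, and hence $t(C_1)>4L$. Let $(x_i^\circ\mid y_j^\circ)$ be an instance in the same cells given by (P3).

If $r=1$, put $k=Rp$. If $r=2$, choose a point $x_2'$ with $\chi(x_2')=0$ as follows.

- If $t(C_2)>L$, take $x'_2=x_2^\circ$, which has colour $0$ by (8).
- Otherwise take $x'_2=x_2$. In this case $C_2$ is mixed, and so inner.

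In either subcase $k=x_2'+Rp-x_2^\circ$ lies in $K$, by (2). Now put
$$x_1'=x_1^\circ+Rp+s(L+1)g,\qquad y_1'=y_1^\circ+k+(L+1)g,$$
and, if $s=2$, put $y_2'=y_2^\circ+(L+1)g$.

The primed points form an instance, since both sides have increased by $k+s(L+1)g$. By (8), each $y'_j$ has colour $1$. Also
$$x_1'\preceq x_1^\circ+(J+2L+2)g\qquad\text{and}\qquad J+2L+2<t(C_1)-J,$$
so $x_1'$ has colour $0$ by (8). This is a violation for $\chi$, a contradiction. Hence $\chi'$ is a solution.

**Step 2: bounding a coordinate.** Let $Y$ be the set of points of colour $0$ in cells with $t\le L$. Every cell that meets $Y$ is mixed. Put $M=(L+1)R$. No $y\in Y$ has $y_i\ge M$ for all $i\in I$. Indeed, $y-(L+1)g$ would then lie in the same cell $C$ as $y$, giving $t(C)>L$.

We claim that some coordinate $i\in I$ is bounded on all of $Y$ by the moderate number $L'=R+|G|RnM$.

Suppose not. For each $i\in I$ choose $y^{(i)}\in Y$ whose $i$th coordinate exceeds $L'$. By (P1) and (P2), $y^{(i)}$ is a point of its cell of norm at most $R$ plus a sum of elements of $G$. Some $k^{(i)}\in G$ with positive $i$th coordinate occurs at least $nM$ times in this sum.

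Choose $i$ so that $k^{(i)}$ is $\preceq$-greatest. Write $y^{(i)}=z+|I|Mk^{(i)}$, with $z$ in the same cell. Then
$$z+M\sum_{j\in I}k^{(j)}\preceq y^{(i)} .$$
So the point on the left lies in $Y$. But all its coordinates in $I$ are at least $M$. This contradiction proves the claim.

Append this coordinate form to the frame, with bound $L'$. It is nonzero on $V$. On a new outer cell, $\chi'$ is constantly $0$ if the old cell containing it has $t>L$, and constantly $1$ otherwise. This proves Proposition 8, and hence Theorem 7. ∎

## 5. Upper bounds

**Proposition 11.** Solvability of a system in dimension $n$ is decidable in nondeterministic time $2^{O(n^2\log n)}$.

*Proof.* Guess a frame of length $n$ within the height bound of Theorem 7, and compute $R$ as in (P2) and (P3). For each residue class $\rho$ modulo $m$, guess an affine function $F_\rho$ with integer coefficients of $n^{O(n^2)}$ bits. Colour the box $\Omega=\{0,\dots,R\}^n$ by giving $x\in\rho$ colour $1$ iff $F_\rho(x)\ge1$. Check that:

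1. the prescribed colours are correct;
2. no violation has all its points in $\Omega$;
3. no two points of $\Omega$ in the same outer cell have different colours.

Fix the residue classes of the points involved. Fix also the rule in (2), or the stopping index and sign in (3). Failure of the check is then an integer linear program with at most $4n$ variables and bit size $n^{O(n^2)}$. There are $n^{O(n)}$ such programs, so the Lenstra–Kannan algorithm performs all checks in time $n^{O(n^2)}$.

Suppose the checks succeed. Every cell meets $\Omega$ by (P2), so the colouring of $\Omega$ extends to a colouring of $\mathbb N^n$ that is constant on cells. By (P3) this extension is a solution.

Conversely, take a solution and frame from Theorem 7. For each $\rho$, consider the following linear constraints on the $n+1$ coefficients of $F_\rho$: require $F_\rho\le0$ on the points of $\Omega\cap\rho$ of colour $0$, and $F_\rho\ge1$ on those of colour $1$. These constraints are feasible by Lemma 5. Applying Cramer's rule on a minimal face of the feasible region and clearing denominators gives an integer solution with $O(n\log(nR))$ bits per coefficient. So some guess succeeds. ∎

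**Proof of the upper bounds in Theorem 1.** It suffices to show that quantifier-free satisfiability is in NEXPTIME for each class of ordered structures involved. Here we use that a semilinear variety satisfies the same quasi-equations as its chains. For involutive chains, combine Lemma 4 and Proposition 11. The other classes reduce to this one.

*Chains and pointed chains.* Every chain $A$ embeds in an involutive chain by the reflection construction; see [GR]. Take an order-reversed copy $A'$ of $A$ and two new elements, ordered as $0<A<A'<\infty$. Put
$$a\cdot b'=(a\to b)',\qquad a'\cdot b'=\infty,\qquad 0\cdot x=0,\qquad \infty\cdot x=\infty\ \ (x\ne0).$$
Let $\neg$ exchange $a$ with $a'$, and $0$ with $\infty$. This multiplication is associative, and $xy\le1'$ iff $x\le\neg y$. So we obtain an involutive chain with $x\to y=\neg(x\cdot\neg y)$, which extends the residual of $A$. For pointed chains, treat the given constant $f$ as a variable.

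*Totally ordered commutative monoids.* Each embeds in the chain of its down-sets.

*The four logics.* Suppose an element $o$ of a chain satisfies $o\cdot o=o\le1$, and put $T=o\to o$. Then $[o,T]$ is a subalgebra. Indeed, it contains $1$, and for $x,y\in[o,T]$,
$$o\le xy\le TT\le T,\qquad o\le x\to y\le o\to T=T .$$
Given a formula about UL- or IUL-chains, replace $\bot$ by a new variable $o$. Add the conditions that $o\cdot o=o\le1$, and that $f$ and all variables lie in $[o,\,o\to o]$. This reduces satisfiability to that in pointed or involutive chains, respectively. For MTL and IMTL, also add $f=o$ and $o\to o=1$. ∎

**Proof of Theorem 2.** Suppose the formula is satisfiable in an IMTL-chain. Read $\bot$ as $f$. The system of Lemma 4 remains solvable when we add $e\preceq0$ for all unit vectors $e$. Take a solution $\chi$ from Theorem 7.

The set $\chi^{-1}(0)$ is coordinatewise upward closed, and by (P2) its minimal elements have norm at most $R$. So the $\approx$-class of $x$ depends only on the numbers $\min(x_i,R)$. By Lemma 3, $A_\chi$ is an IMTL-chain with at most $(R+1)^n+1$ elements. The formula holds in it, and $n=O(N)$.

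Now let $A$ be an MTL-chain. Its reduct without $f$ and $\bot$ embeds in an IMTL-chain, its disconnected rotation [Je]. This is the chain $A'<A$ with $ab'=(a\to b)'$ and $a'b'=1'$. Replace $f$ and $\bot$ in the formula by a variable $o$. Require that $o\cdot o=o$ and that $o$ lie below every variable. Apply the IMTL case, and take the interval $[o,1]$. ∎

## 6. The lower bound

We reduce from SUCCINCT 3SAT, which is NEXPTIME-complete [PY; Pa, Chapter 20]. The input is a Boolean circuit that, given $\kappa\in\{0,1\}^k$, outputs the signs and $k$-bit addresses of the three literals in the $\kappa$th clause of a CNF. The question is whether that CNF is satisfiable.

We shall represent each Boolean variable by a comparison between two monomials. Polynomially many inequalities will enforce all the clauses.

### 6.1 A normal form

Call the original variables $X_{0,\alpha}$. Introduce new variables $X_{s,\kappa}$ for $s=1,2,3$, and call the first index of a variable its *sort*. Replace the $\kappa$th clause $\lambda_1\vee\lambda_2\vee\lambda_3$ by the four clauses
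$$X_{1,\kappa}\vee X_{2,\kappa}\vee X_{3,\kappa},\qquad \neg X_{s,\kappa}\vee\lambda_s\quad(s=1,2,3).$$
The resulting CNF $F$ is satisfiable iff the original one is. The variables of a clause have distinct sorts, and

> **(F1)** two distinct clauses of $F$ share at most one variable.

Write literals as "$X_{s,\alpha}=b$". The *type* of a clause is the set of pairs $(s,b)$ in its literals. There are seven possible types.

The *record* of a clause arising from $\kappa$ is the string $z\in\{0,1\}^T$ listing the bits of $\kappa$, all products $\kappa_i\kappa_j$, and the values of all gates of the circuit on input $\kappa$. For each type $c$ we can construct in polynomial time a CNF $\Gamma_c$ in $z_1,\dots,z_T$ whose satisfying assignments are exactly the records of the clauses of type $c$.

A clause is determined by its type and record. The $d$th address bit of its variable of sort $s$ is $z_{\pi(c,s,d)}$, for a fixed position $\pi(c,s,d)$. Furthermore,

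> **(F2)** the sum $z+z'\in\mathbb N^T$ of two records determines the unordered pair $\{z,z'\}$.

Indeed, $\kappa+\kappa'$ determines the positions where $\kappa$ and $\kappa'$ differ, and their values elsewhere. For two positions $i,j$ where they differ, $\kappa_i\kappa_j+\kappa'_i\kappa'_j=1$ iff $\kappa_i=\kappa_j$.

### 6.2 The inequalities

We use the following *letters*, where $1\le i\le T$, $\ 1\le d\le k$, $\ b,\varepsilon\in\{0,1\}$, $c$ is a type and $s$ is a sort:

- *states* $h,\ \ell,\ q^c,\ h_i^c,\ \ell_i^c$, with the convention $h^c_0=h$ and $\ell^c_0=\ell$;
- *record letters* $r^c_{i,\varepsilon}$, and a *token* $\tau^c_\gamma$ for each clause $\gamma$ of $\Gamma_c$;
- *address letters* $a_0^{s,b}$ and $a^{s,b}_{d,\varepsilon}$.

Let $n$ be the number of letters. We write monomials in the letters additively, as elements of $\mathbb N^n$. Put
$$A^{s,b}(\alpha)=a_0^{s,b}+\sum_d a^{s,b}_{d,\alpha_d}.$$
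For each type $c$, omitting the superscript $c$, define
$$R_{i,\varepsilon}=r_{i,\varepsilon}+\sum_{\gamma\text{ contains }z_i=\varepsilon}\tau_\gamma,\qquad\tau=\sum_\gamma\tau_\gamma,$$
$$O_{i,\varepsilon}=\sum_{(s,b)\in c}\ \sum_{d:\,\pi(c,s,d)=i}a^{s,b}_{d,\varepsilon},\qquad O_0=\sum_{(s,b)\in c}a_0^{s,b}.$$
Define $\bar O_{i,\varepsilon}$ and $\bar O_0$ in the same way, with $a^{s,1-b}$ in place of $a^{s,b}$. Let $\mathcal E$ consist of the following inequalities, for all $c$, $i$ and $\varepsilon$:
$$\begin{aligned}
&\text{(E1)}\quad h_{i-1}\le h_i+R_{i,\varepsilon}+O_{i,\varepsilon}, &\qquad&\text{(E2)}\quad h_T+\tau\le q+O_0,\\
&\text{(E3)}\quad \ell_i+R_{i,\varepsilon}+\bar O_{i,\varepsilon}\le\ell_{i-1}, &&\text{(E4)}\quad q+\bar O_0\le\ell_T+\tau .
\end{aligned}$$
The set $\mathcal E$ is computable in polynomial time.

Consider a clause of type $c$ with record $z$ and variables $X_{s,\alpha_s}$. Its *corners* are the monomials
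$$q+\Big(\sum_iR_{i,z_i}-\tau\Big)+\sum_{(s,b)\in c}A^{s,\beta_s}(\alpha_s),\qquad\beta_s\in\{0,1\}.$$
They lie in $\mathbb N^n$ because $z$ satisfies $\Gamma_c$. Call $\beta_s$ the *value* of the corner at $X_{s,\alpha_s}$. The *top* corner has $\beta_s=b$ for all $(s,b)\in c$, and the *bottom* corner has $\beta_s=1-b$ for all $(s,b)\in c$.

Following the bits of $z$, we get from $h$ to the top corner by $T+1$ applications of (E1) and (E2). Likewise, we get from the bottom corner to $\ell$ by $T+1$ applications of (E4) and (E3).

Finally, read letters as propositional variables and monomials as products, and define
$$\psi=1\wedge\bigwedge_{(u\le v)\in\mathcal E}(u\to v),\qquad\varphi=(\psi^{2T+2}\cdot h)\to\ell .$$

**Lemma 12.** If $F$ is unsatisfiable, then $\mathcal E$ implies $h\le\ell$ in every totally ordered commutative monoid, and $1\le\varphi$ holds in every chain.

*Proof.* Given values for the letters, set $X_{s,\alpha}=1$ iff $A^{s,1}(\alpha)>A^{s,0}(\alpha)$. Some clause is false under this assignment. For each of its literals, $A^{s,b}(\alpha_s)\le A^{s,1-b}(\alpha_s)$. So its top corner is at most its bottom corner. If $\mathcal E$ holds, it follows that $h\le\ell$.

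In a chain, every valuation satisfies $\psi\cdot u\le v$ for each inequality $u\le v$ of $\mathcal E$. The same $2T+2$ steps therefore give $\psi^{2T+2}\cdot h\le\ell$. ∎

### 6.3 The countermodel

**Lemma 13.** If $F$ is satisfiable, there is a valuation in a finite IMTL-chain that satisfies $\mathcal E$ and $\ell<h$. Under it, $\psi=1$ and $\varphi<1$.

*Proof.* Let $U\subseteq\mathbb Q^n$ be the span of the differences $v-u$, for $(u\le v)\in\mathcal E$, and of all *switches* $A^{s,1}(\alpha)-A^{s,0}(\alpha)$. Put $\Phi=(h+U)\cap\mathbb N^n$. Then $\Phi$ contains $h$, all corners, and $\ell$. The sum of the state coordinates vanishes on $U$, so each point of $\Phi$ contains exactly one state.

**Step 1: a point $x\in\Phi$ with state $q^c$ is a corner.** Write $x-h$ as a combination of switches and, for each type, of the vectors
$$h_i+R_{i,\varepsilon}+O_{i,\varepsilon}-h_{i-1},\qquad q+O_0-h_T-\tau,$$
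$$\ell_i+R_{i,\varepsilon}+\bar O_{i,\varepsilon}-\ell_{i-1},\qquad q+\bar O_0-\ell_T-\tau .$$
Call their coefficients $\mu_{i,\varepsilon},\ \mu,\ \nu_{i,\varepsilon},\ \nu$, respectively. Since $x$ contains no $h_i$ or $\ell_i$, for every type and every $i$ we have
$$\mu_{i,0}+\mu_{i,1}=\mu,\qquad\nu_{i,0}+\nu_{i,1}=\nu.\tag{9}$$

The multiplicity of $q$ in $x$ is $\mu+\nu$. This is $1$ for type $c$ and $0$ for the other types. The multiplicity of $r_{i,\varepsilon}$ is $\mu_{i,\varepsilon}+\nu_{i,\varepsilon}$, which must be a nonnegative integer. By (9), these multiplicities vanish for the other types, and for type $c$ they select one bit $z_i$ for each $i$.

The record and token part of $x$ is therefore $\sum_iR_{i,z_i}-\tau$. It is nonnegative, so $z$ satisfies $\Gamma_c$ and is the record of a clause. Let $\alpha_s$ be the addresses in this clause.

Now identify the address letters $a^{s,0}$ and $a^{s,1}$ that have the same subscripts. This kills the switches and identifies $O$ with $\bar O$. So, up to the superscripts $b$, the address part of $x$ is $\sum_{(s,b)\in c}A^{s,b}(\alpha_s)$.

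It remains to check the superscripts. For any $s,b,d$, the multiplicities in $x$ of $a^{s,b}_{d,0}$ and $a^{s,b}_{d,1}$ add up to that of $a_0^{s,b}$. Indeed, this linear equation holds for every switch, and by (9) it holds for the total contribution of each type. Hence all address letters of sort $s$ in $x$ carry the same superscript, and $x$ is a corner.

**Step 2: colouring $\Phi$.** Fix a satisfying assignment of $F$. In each clause, choose a variable whose literal is true. Give colour $1$ to the points of $\Phi$ with a state $h^c_i$, and colour $0$ to those with a state $\ell^c_i$, for $0\le i\le T$. Give a corner colour $1$ iff its value at the chosen variable of its clause agrees with the assignment.

Suppose $x+y=x'+y'$ with all four points in $\Phi$, where $x,y$ have colour $0$ and $x',y'$ have colour $1$. Comparing states shows that all four are corners. Compare their types and records, using (F2). After exchanging $x'$ and $y'$ if necessary, $x,x'$ are corners of one clause $C$, and $y,y'$ are corners of one clause $C'$. Let $X$ and $X'$ be the chosen variables of $C$ and $C'$.

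The difference of two corners of a clause determines the variables at which they differ, and the direction of each change. Passing from $x$ to $x'$ changes the value at $X$ to the assigned one. Since $x'-x=y-y'$, the variable $X$ occurs in $C'$, and $y$ has the assigned value at $X$. Symmetrically, $X'$ occurs in $C$.

If $X\ne X'$, then (F1) gives $C=C'$, which is impossible since a clause has only one chosen variable. So $X=X'$. But then $y$ has colour $1$, a contradiction. Thus no such equation holds in $\Phi$.

**Step 3: extending the colouring.** There is a linear form $\deg$ that vanishes on $U$ and is positive on every letter. To construct it, give tokens and address letters degree $1$. For a large integer $W$, choose positive degrees for the record letters so that $\deg(R_{i,\varepsilon}+O_{i,\varepsilon})=W$. Then, for a sufficiently large integer $N$, put
$$\deg h_i=\deg\ell_i=N-iW,\qquad\deg q=N-TW+\deg\tau-\deg O_0 .$$

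Order $\mathbb Q^n/U$ lexicographically by a basis of linear forms beginning with $-\deg$. For $x\notin\Phi$, put $\chi(x)=1$ if the class of $x-h$ is positive, and $\chi(x)=0$ if it is negative. On $\Phi$, use the colouring of Step 2.

In a violation of 2-asummability, all four of these classes would have to be zero. So all four points would lie in $\Phi$, which Step 2 excludes. Hence $\chi$ is 2-asummable.

**Step 4: the chain.** Let $(u\le v)\in\mathcal E$ and $x\in\mathbb N^n$. The points $x+u$ and $x+v$ are congruent modulo $U$. If they lie outside $\Phi$, they have the same colour. If they lie in $\Phi$, then:

- for (E1), $x+v$ has state $h_i$, and so has colour $1$;
- for (E2), $x+v$ is a top corner by Step 1, and so has colour $1$;
- for (E3), $x+u$ has state $\ell_i$, and so has colour $0$;
- for (E4), $x+u$ is a bottom corner by Step 1, and so has colour $0$.

Thus $u\preceq v$.

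If $e$ is a letter and $\chi(x+e)=1$, then $\deg x<\deg h$, so $\chi(x)=1$. Thus $e\preceq0$. All points of degree greater than $\deg h$ are $\approx$-equivalent, and there are only finitely many other points. By Lemma 3, $A_\chi$ is a finite IMTL-chain, and the valuation $e\mapsto[e]$ satisfies $\mathcal E$. Finally, $\chi(\ell)=0$ and $\chi(h)=1$ give $[\ell]\le f<[h]$. ∎

**Proof of the lower bounds in Theorem 1.** If $F$ is unsatisfiable, then $1\le\varphi$ holds in all chains, so $\varphi$ is a theorem of UL. If $F$ is satisfiable, then $\varphi$ fails in a finite IMTL-chain. This proves coNEXPTIME-hardness for every logic between UL and IMTL, and for all the problems in parts (1) and (2). For part (3), use the universal sentence stating that $\mathcal E$ implies $h\le\ell$. ∎
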